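\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{TEO}{Theorem}[section]
\newtheorem{PROP}[TEO]{Proposition}
\newtheorem{LEM}[TEO]{Lemma}
\newcommand\Co{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\RR{\mathcal R}
\newcommand\val{\operatorname{val}}

\begin{document}

\title{On the Gaussian maps of \'etale cyclic coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to C$ be a general \'etale cyclic covering of degree $\ell$ of a curve of genus $g\geq c\ell$, where $c$ is an absolute constant. Using cycles of elliptic curves, we show that the $k$-th Gaussian map of $X$ is surjective if $g(X)\geq (k+1)(k+4)$ and injective otherwise, except possibly when $\ell$ is even and $g(X)=(k+1)(k+4)\pm1$. If $g\geq 3$ is odd and $g(X)$ is large, then all Gaussian maps have maximal rank on every nontrivial eigenspace, however large $\ell$ is.
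\end{abstract}

\maketitle

\section{Introduction}

Let $\RR_{g,\ell}$ be the irreducible moduli space of pairs $[C,A]$, with $C$ a smooth complex curve of genus $g$ and $A$ a line bundle of order $\ell$. Such a pair determines an \'etale cyclic covering $X\to C$ of genus $G=\ell(g-1)+1$. We study the Gaussian maps $\mu_k$ of $\omega_X$, of all orders $k$.

\begin{TEO}\label{main}
There is an absolute constant $c$ with the following property. Let $\ell\geq1$ and $g\geq c\ell$, and let $[C,A]\in\RR_{g,\ell}$ be general. Let $k\geq0$, and if $\ell$ is even assume that $G\neq(k+1)(k+4)\pm1$. Then $\mu_k$ is surjective if $G\geq(k+1)(k+4)$, and injective otherwise.
\end{TEO}

The maps $\mu_k$ commute with the Galois group. Away from the invariant part, we can keep the base genus fixed and let the degree grow.

\begin{TEO}\label{second}
There is an absolute constant $G_0$ with the following property. Let $g\geq3$ be odd, let $G\geq G_0$, and let $[C,A]\in\RR_{g,\ell}$ be general. Then every $\mu_k$ has maximal rank on every nontrivial eigenspace of the Galois group.
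\end{TEO}

We do not compute $c$ and $G_0$, and we do not decide the two cases excluded in Theorem \ref{main}. Some hypothesis on $g$ is needed there. Indeed, for $g=2$ the curve $X$ lies on an abelian surface, so $\mu_2$ is not surjective by \cite{cfp}.

Wahl \cite{wahl} showed that $\mu_1$ is not surjective for a curve on a K3 surface. For the general curve, $\mu_1$ is surjective in genus $10$ and in genus at least $12$ \cite{chm}. Calabri, Ciliberto and Miranda \cite{ccm} proved that $\mu_2$ has maximal rank for the general curve, and asked about the higher maps. Rios Ortiz \cite{ro} obtained surjectivity of $\mu_k$ in genus greater than $4(k+2)^2+2$. The even maps are related to the second fundamental form of the Torelli map \cite{fr}. On the Prym side, the first Gaussian map of $\omega_C\otimes A$ was treated by Barchielli and Frediani \cite{bf} and the second in \cite{cf}. The mixed map of $\omega_C$ and $\omega_C\otimes A$ was treated in \cite{cv}, and higher orders in \cite{fs}.

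Statements on these individual bundles do not determine the ranks on $X$. We have $H^0(\omega_X)=\bigoplus_i H^0(\omega_C\otimes A^i)$, and all the products of two summands with the same total exponent map to one target, so they have to be controlled together. The case $\ell=1$ of Theorem \ref{main} answers the question of \cite{ccm} in large genus. For $\ell$ proportional to $g$, the theorem gives maximal rank on subvarieties of $\mathcal M_G$ of dimension only $O(\sqrt G)$.

We degenerate $C$ to a cycle of elliptic curves. The use of slopes to follow products of sections comes from limit linear series \cite{eh} and tropical independence \cite{jp}. On each component we are led to an interpolation problem at one fat point of an elliptic ruled surface, which we study as the elliptic curve acquires a node. This step was suggested by OpenAI's proof of Nagata's conjecture (\cite{oai}, see \cite{te}), although no result of that work is used.

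In section 2 we construct the degeneration. In section 3 we recall the Gaussian maps and compute their limit. In section 4 we study the conditions imposed by one component. In section 5 we prove the two theorems. In section 6 we compute the class of the degeneracy locus when $\mu_k$ is generically bijective.

\section{Cycles of elliptic curves}

Put $n=g-1\geq2$ and $N=\ell n$. For $a\in\Z/N$ take an elliptic curve $E_a$ with two points $p_a^\pm$ whose difference is not torsion, and glue $p_a^+$ to $p_{a+1}^-$. The dual graph is a circle with vertices $a$ and edges $e=a+\frac12$. Give each edge a positive integer length $\tau_e$. We assume that all these data have period $n$, so the curve is an \'etale $\Z/\ell$-covering of a cycle of genus $g$. Smooth the latter over $\Co[[\pi]]$, with local equations $uu'=\pi^{\tau_e}$. The covering extends, and we write $X$ for its generic fibre.

Let $\omega\neq0$ be a differential on $X$. At the node $a+\frac12$ expand it as $\sum b_ru^r\,du/u$, where $u$ is the coordinate at $p_a^+$. The functions $t\mapsto\min_r(\operatorname{ord}b_r+rt)$, for $0\le t\le\tau_e$, glue to a continuous function $\val\omega$ on the circle. It is concave on each edge, and its value at $a$ is the order of $\omega$ along $E_a$.

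If $\sigma^-,\sigma^+$ are the slopes before and after $a$, the leading term of $\omega$ on $E_a$ has orders $-\sigma^--1$ at $p_a^-$ and $\sigma^+-1$ at $p_a^+$, and it is regular elsewhere. Since $p_a^+-p_a^-$ is not torsion,
\begin{equation}\label{slope}
\sigma^+\le\sigma^-+1,\qquad\text{unless }(\sigma^-,\sigma^+)=(-1,1).
\end{equation}

On the universal cover of the circle, attach to each lift of $a$ the convex function which vanishes there and grows with slope $r$ on the $r$-th edge in either direction. Let $\psi_a$ be the minimum of these functions. We assume that the two branches of $\psi_a$ meet in the interior of an edge.

This excludes finitely many hyperplanes in the space of periodic lengths. Indeed, at a vertex not opposite to $a$ the branches differ when the lengths are constant. At the opposite vertex, $\tau_{a+1/2}$ occurs in their difference with coefficient $\ell(1-n)/2$ for $\ell$ even and $(\ell+1)/2$ for $\ell$ odd.

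\begin{LEM}
There are differentials $\omega_a$ on $X$ with $\val\omega_a=\psi_a$.
\end{LEM}

\begin{proof}
On the edge where the branches meet, $\psi_a$ has slopes $r$ and $r-N-1$, for some $r$. As $X$ has genus $N+1$, there is $\omega\ne0$ whose coefficients $b_m$ on this edge vanish for $r-N-1<m<r$. So either its initial slope on this edge is at least $r$, or its final slope is at most $r-N-1$.

In the first case \eqref{slope} shows that on all the other edges the slopes of $\val\omega$ are at least those of $\psi_a$. In the second case they are at most those of $\psi_a$. If only one case occurred, $\val\omega-\psi_a$ would be monotone and nonconstant on the circle. Hence both occur. By \eqref{slope} the two extreme slopes are then exactly $r$ and $r-N-1$, and $\val\omega-\psi_a$ is constant.
\end{proof}

Choose the $\omega_a$ equivariantly. Add an invariant differential $\omega_*$ whose reduction has residue $\pm1$ at every $p_a^\pm$. These form a basis of $H^0(\omega_X)$, because their reductions are independent.

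By the \emph{size} of an arc we mean its number of edges. The \emph{cost} of the arc from $a$ to $a+d$ is
$$\sum_{r=1}^d\min(r,d+1-r)\,\tau_{a+r-1/2}.$$
By convexity on the universal cover, $\psi_a+\psi_{a'}$ attains its minimum exactly on the middle vertex or middle edge of the cheaper arc joining $a$ and $a'$, and on both middles in case of a tie. Call an arc \emph{cheap} if it is cheaper than its complement. For nearly constant lengths, all arcs of size less than $N/2$ are cheap. The arcs of a given size form $n$ orbits under $\Z/\ell$, which are cyclically ordered.

\begin{LEM}\label{lengths}
Let $\ell$ be odd, and let $n\geq100\ell$ be large. The lengths can be chosen so that the cheap arcs are those of size less than $D$, together with:
\begin{enumerate}
\item $n/2$ consecutive orbits of size $D$, if $N=2D$;
\item $n-b$ consecutive orbits of size $D$ and $b$ consecutive orbits of size $D+1$, if $N=2D+1$ and $0\le b\le n/4$ is given.
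\end{enumerate}
\end{LEM}

\begin{proof}
The conditions are open and homogeneous, so we may use real lengths $\tau_e=1+y\cos(2\pi(e-e_0)/n)$, with $e_0$ general. For an arc of size $d$ and midpoint $t$, its cost minus the cost of its complement is
$$\sum_e\tau_e\Big(\frac d2-|e-t|\pm\frac12\Big)=-A_d+yB_d\cos\frac{2\pi(t-e_0)}n .$$
Here the sign is $+$ on the arc, and $A_d=\lfloor(N-d+1)^2/4\rfloor-\lfloor(d+1)^2/4\rfloor$. Since $\ell$ is odd, summing the term $|e-t|$ twice by parts gives $B_d=n^2/\pi^2+O(n)$.

If $N=2D$, then $A_D=0$ and we take $y$ small. If $N=2D+1$, then $A_D=N/4+O(1)$ and $A_d\geq3N/4+O(1)$ for $d<D$. Let $y$ grow from $0$ to $\pi^2\ell/(2n)<1$. The arcs of size less than $D$ stay cheap, while about $n/3$ consecutive orbits of size $D$ are replaced by their complements, one at a time.
\end{proof}

\section{The Gaussian maps of the covering}

\subsection{Gaussian maps}

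Let $W_k\subset H^0(\omega_X)^{\otimes2}$ be the space of tensors of symmetry $(-1)^k$ which vanish to order at least $k$ along the diagonal of $X\times X$. The leading term along the diagonal defines the $k$-th Gaussian map
$$\mu_k:W_k\to H^0(\omega_X^{k+2}),\qquad\ker\mu_k=W_{k+2}.$$
A superscript $\zeta$, with $\zeta^\ell=1$, will denote an eigenspace. Fix $j$ and put
$$\epsilon=(-1)^j,\qquad\kappa=\frac{1+\epsilon}2,\qquad D_0=\binom{j+1}2-2,\qquad R=n(D_0+1+\kappa).$$
Let $\mathcal S$ be $S^2H^0(\omega_X)$ if $j$ is even, and $\Lambda^2H^0(\omega_X)$ if $j$ is odd.

Each eigenspace of $H^0(\omega_X^{k+2})$ has dimension $(2k+3)n$. Hence $\dim W_j^\zeta\geq\dim\mathcal S^\zeta-R$, with equality exactly when all $\mu_k^\zeta$ with $k<j$ and $k\equiv j\pmod 2$ are surjective. If $W_j^\zeta=0$, all $\mu_k^\zeta$ with $k\geq j-2$ and $k\equiv j\pmod 2$ are injective. So we have to prove that
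\begin{equation}\label{goal}
\dim W_j^\zeta\le\max(0,\dim\mathcal S^\zeta-R).
\end{equation}
For $j=k+2$, the equality $G=(k+1)(k+4)$ reads $N=2D_0+1$.

\subsection{Strategy of the proof}

We attach to each arc a vector of jets along the diagonals of the surfaces $E_a\times E_a$. These vectors do not depend on the lengths $\tau_e$, which only decide which of them occur in the limit. We show that the arcs of size less than $D_0$ give independent vectors, and that those of size at most $D_0+1$ give rank at least $R$ in each eigenspace. Near $N=2D_0+1$ we use the cyclic symmetry and Lemma \ref{lengths} to choose among the arcs of size $D_0$ and $D_0+1$.

\subsection{The limit on one component}

Let $E=\Co/(2\pi i\Z+\Z\log q)$, with points $p^\pm$ and $\delta=p^+-p^-$. Let $\theta$ be the odd theta function with $\theta'(0)=1$, and let $Z=\theta'/\theta$. For $(x,y)\in E\times E$ put
$$z=x-y,\qquad w=\frac{\theta(x-p^+)\theta(y-p^-)}{\theta(x-p^-)\theta(y-p^+)},\qquad\Phi(z,t)=\frac{\theta(z+t)}{\theta(z)\theta(t)},$$
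$$\eta(x)=Z(x-p^+)-Z(x-p^-),\qquad\chi^\pm=Z(y-p^\pm)-Z(x-p^\pm).$$
We may assume that $\omega_*$ reduces to $\eta\,dx$. For $r\neq0$ the following are rational functions on $E\times E$:
\begin{gather*}
S_r=w^r\Phi(z,r\delta),\qquad T_r=-w^r\partial_1\Phi(z,r\delta),\\
Q_r^\pm=\pm\frac1r\frac{\partial S_r}{\partial p^\pm}=\chi^\pm S_r+w^r\partial_2\Phi(z,r\delta).
\end{gather*}
Put also $S_0=1$ and $T_0=-Z'(z)$. For $r\ne0$, exchanging $x$ and $y$ sends $S_r$ to $-S_{-r}$ and $Q_r^\pm$ to $Q^\pm_{-r}$.

Let $\phi_r\,dx$ be a differential on $E$ with slopes $(\sigma^-,\sigma^+)$ equal to $(r,r+1)$, $(-1,1)$ or $(r-1,r)$, according as $r>0$, $r=0$ or $r<0$. It is unique up to a scalar. For $r\geq1$ we have, up to nonzero scalars,
\begin{equation}\label{fay}
\begin{gathered}
\phi_r(x)\phi_{-r}(y)=S_{r+1}-S_r,\\
\phi_{r-1}(x)\phi_{-r}(y)=Q_r^+,\qquad\phi_r(x)\phi_{1-r}(y)=Q_r^-.
\end{gathered}
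\end{equation}
These are forms of Fay's identity \cite{fay}. To check them, note that $S_r$ has residue $1$ along the diagonal, so the right hand sides are regular there, and compare orders at $p^\pm$.

An arc of size $2r$ with middle vertex $a$ thus contributes $S_{r+1}-S_r$ on $E_a\times E_a$. An arc of size $2r-1$ with middle edge $a+\frac12$ contributes $Q_r^+$ on $E_a\times E_a$ and $Q_r^-$ on $E_{a+1}\times E_{a+1}$. These two come with the same coefficient, because both have leading term $(u_1/u_2)^r\,du_1du_2/(u_1u_2)$ at the node. The products $\omega_a^2$ and $\omega_*\omega_a$ contribute $1$ and $\eta(x)$ on $E_a\times E_a$, and $\omega_*^2$ contributes $\eta(x)\eta(y)$ on every component. All contributions are symmetrized with the sign $\epsilon$.

Let $\Sigma_D$ be the vector space with a basis given by all arcs of size $1,\dots,D$, by the $\omega_*\omega_a$ and, if $j$ is even, by the $\omega_a^2$ and $\omega_*^2$. Then
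\begin{equation}\label{dim}
\dim\Sigma_D^\zeta=R+n(D-D_0)+\kappa_\zeta,
\end{equation}
where $\kappa_1=\kappa$ and $\kappa_\zeta=0$ for $\zeta\ne1$. A \emph{relation} is an element of $\Sigma_D$ whose contribution to each $E_a\times E_a$ vanishes to order $j$ along the diagonal. The \emph{rank} of a subspace is its dimension modulo relations.

Divide each product of two basis differentials by $\pi$ to the power of its minimal valuation. These elements span an invariant lattice in $\mathcal S$. The reduction $\overline{\mathcal S}$ of this lattice embeds in $\bigcup_D\Sigma_D$: the product $\omega_a\omega_{a'}$ goes to a multiple of the cheap arc joining $a$ and $a'$, or to a combination of both arcs in case of a tie. The elements of $W_j$ in the lattice reduce to relations. By semicontinuity, \eqref{goal} holds for the general covering as soon as, for some choice of the data,
\begin{equation}\label{goal2}
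\overline{\mathcal S}{}^\zeta\text{ contains no nonzero relation, or has rank at least }R.
\end{equation}

We now write out the equations of a relation. Put $M=\lfloor D/2\rfloor+1$ and $M'=\lceil D/2\rceil$. A Laurent polynomial $f$ has \emph{parity} $\epsilon$ if $f(1/w)=\epsilon f(w)$. An element of $\Sigma_D$ gives on each edge a Laurent polynomial of parity $\epsilon$ and degree at most $M'$. Its coefficient of $w^r$, for $r\geq1$, is that of the arc of size $2r-1$ centred there, and its constant term $f_0$ is the coefficient of $\omega_*^2$.

If $f^-$ and $f^+$ are the polynomials before and after a vertex, the contribution to that component is
$$F=\sum_{r\ne0}(f_r^+Q_r^++f_r^-Q_r^-)+f_0\,\eta(x)\eta(y)+\sum_{|r|\le M}b_rS_r+b'(\eta(y)-\eta(x)).$$
Here $b_0=0$ for $j$ odd and $b'=0$ for $j$ even. We have used the first of the identities
$$S_1-S_{-1}=\eta(x)+\eta(y)+\text{const},\qquad S_1+S_{-1}=2Z(z)+\chi^++\chi^-,$$
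both of which follow by comparing poles.

The involution $(x,y)\mapsto(p^++p^--y,\,p^++p^--x)$ preserves the diagonal, fixes $z$ and $w$, and exchanges $\chi^+$ and $\chi^-$. So for a relation the odd and even parts of $F$ both vanish to order $j$. Put $v=f^+-f^-$. The odd part is
\begin{equation}\label{odd}
\tfrac12(\eta(y)-\eta(x))\Big(\sum_{r\neq0}v_rS_r+2b'\Big),
\end{equation}
and its last factor must vanish to order $j-1$.

Put $f=(f^++f^-)/2$ and $\hat f=(w-2+w^{-1})f$. The even part has the form
\begin{equation}\label{even}
\sum_r\hat f_rT_r+\sum_{|r|\le M+1}h_rS_r .
\end{equation}
Indeed, $Q_r^++Q_r^-=(S_1+S_{-1}-2Z(z))S_r+2w^r\partial_2\Phi(z,r\delta)$ is a sum of three elliptic functions $w^{m}\varphi_m(z)$, with $m=r-1,r,r+1$. Their leading terms at $z=0$ are $z^{-2}$, $-2z^{-2}$ and $z^{-2}$, and each lies in the span of $S_m$ and $T_m$. In the same way $\eta(x)\eta(y)-(T_1-2T_0+T_{-1})$ lies in the span of $1$ and $\eta(x)+\eta(y)$.

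This also shows that $h_{M+1}=0$ if $M'<M$, and that $h_{M+1}=(Z(\delta)+Z(M\delta))f_M$ if $M'=M$. Given $f$, the remaining $h_r$ determine the $b_r$.

\section{The conditions imposed by one component}

In this section $j$ is large and $|D-D_0|\le1$. Put $c_j=\sum_{k\geq0}\max(j-2k,0)=\lfloor(j+1)^2/4\rfloor$ and
$$\alpha=c_j-M-\kappa,\qquad\beta=M'+1-\kappa-c_{j-1},\qquad\nu=c_{j-1}-(j-1).$$
Then $\beta-\alpha=D-D_0$, and both $\alpha$ and $\beta$ are $j/4+O(1)$.

Let $P$ be the space of Laurent polynomials of parity $\epsilon$ and degree at most $M'$ which vanish to order $j$ at $w=1$. Let $P_0$ be the subspace with zero constant term. With $J=\lfloor j/2\rfloor$ we have
$$\dim P_0=\dim P-\kappa=M'-J=\beta+\nu+J-1.$$

\subsection{The nodal limit}

Write $\lambda=e^\delta$. Let $V_\lambda\subset P_0$ be the space of the polynomials
\begin{equation}\label{V}
v(w)=H(\lambda^{1/2}w)-H(\lambda^{-1/2}w),
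\end{equation}
where $H$ has parity $-\epsilon$ and degree at most $M'$, and vanishes to order $m_k=\max(j-1-2k,0)$ at $\lambda^{k+1/2}$ for all $k\geq0$. This space has dimension $\beta$. Its elements vanish to order $m_k$ at $\lambda^k$ for $k\geq1$, and $\sum_{k\geq1}m_k=\nu$.

Write $f^{[i]}=(w\,d/dw)^if$. For $0\le i<j$ put $t_i=\lfloor(j-1-i)/2\rfloor$. For $k\geq1$, give the linear form $Y_{i,k}(f)=\hat f^{[i]}(\lambda^k)$ the \emph{weight} $t_i-2k+2$. Call a set of $\alpha$ such forms \emph{optimal} if its total weight is maximal. Let $\Lambda^-_\lambda$ be the span of the forms which lie in every optimal set, and $\Lambda^+_\lambda$ the span of those which lie in some optimal set.

For $0\le u\le t_0$ there are $u+1$ or $u+2$ forms of weight $t_0-u$. So only indices $i,k=O(\sqrt j)$ occur in optimal sets, and $\dim\Lambda_\lambda^\pm=\alpha+O(\sqrt j)$. Each of $\Lambda_\lambda^\pm$ expresses the vanishing of $f$ to certain fixed orders at the points $\lambda^k$. In particular $\Lambda_\lambda^+$ kills $V_\lambda$.

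\begin{PROP}\label{limit}
Fix a real $\lambda>1$ and let $q$ be small. The vanishing of $F$ to order $j$ determines the $b_r$ and $b'$ from $f^\pm$. It forces $f^\pm\in P$, $v\in V_{q,\lambda}$ and $\Lambda_{q,\lambda}(f)=0$, for certain subspaces $V_{q,\lambda}\subset P$ and $\Lambda_{q,\lambda}\subset P^*$. As $q\to0$, these tend to $V_\lambda$ and to a space $\Lambda_\lambda$ of dimension $\alpha$. The latter depends algebraically on $\lambda^{1/2}$, and $\Lambda_\lambda^-\subset\Lambda_\lambda\subset\Lambda_\lambda^+$.
\end{PROP}

\begin{proof}
Put $w=e^s$. Since $s=z\eta(y)+O(z^2)$ and $\eta$ is not constant, \eqref{even} vanishes to order $j$ along the diagonal exactly when its expansion in $(z,s)$ has no term of total degree less than $j$.

Put $H_0=h_0$ and $H_r=h_r/(\lambda^{r/2}-\lambda^{-r/2})$ for $r\ne0$. Then $H=\sum H_rw^r$ has parity $\epsilon$. Let $h(w)=H(\lambda^{1/2}w)-H(\lambda^{-1/2}w)$. We use Kronecker's expansion (see \cite{za})
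$$\Phi(z,t)=\tfrac12\coth\tfrac z2+\tfrac12\coth\tfrac t2-2\sum_{m,k\geq1}q^{mk}\sinh(mz+kt).$$
It turns \eqref{even} into
$$\frac{\hat f(w)}{4\sinh^2\frac z2}+\frac{h(w)}2\coth\frac z2+\frac{H(\lambda^{1/2}w)+H(\lambda^{-1/2}w)}2+K(z,s)+\epsilon K(-z,-s),$$
where $K=\sum_{m,k\geq1}q^{mk}e^{mz}(m\hat f-h)(\lambda^kw)$. The coefficient of $z^{-2}$ gives $f\in P$, and that of $z^{-1}$ gives $h=O(s^{j+1})$. The first two terms then impose nothing further.

Put $X_{i,0}=H^{[i]}(\lambda^{1/2})$ and $X_{i,k}=h^{[i]}(\lambda^k)$ for $k\geq1$. For each $0\le i<j$ we are left with $t_i+1$ equations. They are $X_{i,0}=0$ if $j-i$ is odd, and
$$\tfrac12\rho(0)X_{i,0}+\sum_{m,k\geq1}q^{mk}\rho(m)(mY_{i,k}-X_{i,k})=0$$
for every polynomial $\rho$ of degree less than $j-i$ with $\rho(-m)=(-1)^{j-i}\rho(m)$. Choosing the $\rho$ by Lagrange interpolation, we can write these equations as
\begin{gather*}
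X_{i,0}+\sum_kO(q^{(t_i+1)k})=0,\\
\sum_k\Big(q^{mk}(mY_{i,k}-X_{i,k})+O(q^{(t_i+1)k})\Big)=0\qquad(1\le m\le t_i),
\end{gather*}
where the $k$-th error term involves only $X_{i,k}$ and $Y_{i,k}$.

Expand the exterior product of these $t_i+1$ forms. Suppose a monomial has $N_u$ factors with $k\geq u$. By the rearrangement inequality, its coefficient has order at least $\sum_{u\geq1}\binom{N_u+1}2$ in $q$. Among the monomials with $b\le t_i$ factors $Y$, this bound is smallest only for
$$X_{i,0}\wedge\dots\wedge X_{i,t_i-b}\wedge Y_{i,1}\wedge\dots\wedge Y_{i,b}.$$
For this monomial the bound is attained, with leading coefficient $\pm1$ when $2b\le t_i$, because a repeated index $k$ contributes the determinant of $(1,m)$ and $(1,m+1)$. Passing from $b-1$ to $b$ lowers the order by $\binom{t_i-2b+2}2$ when $2b\le t_i$. Larger values of $b$ do not lower it further.

Now multiply over all $i$. The unknowns are $f\in P$ and the $M+\kappa=c_j-\alpha$ free coefficients of $H$. Take the component of the product which has top degree in the latter. If it is nonzero, the equations determine $H$ from $f$, and this component is the Pl\"ucker vector of the space $\Lambda_{q,\lambda}$ of the $\alpha$ equations that remain on $f$.

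Only monomials with at most $\alpha$ factors $Y$ contribute to this component. Those with fewer contribute only through $h_{M+1}$, which stays bounded as $q\to0$. The weights in an optimal set are at least $2$, so the terms of lowest order are exactly those whose factors $Y$ form an optimal set. Exterior products of distinct optimal sets are linearly independent. It remains to find one with a nonzero coefficient.

Take the optimal set which resolves ties in favour of the larger $i$. It is accompanied by the $X_{i,k}$ with $0\le k\le a_i$, and the sequence $a_i$ is nonincreasing. Since $H^{[i]}(\lambda^{k+1/2})=X_{i,0}+\dots+X_{i,k}$, these forms impose $M+\kappa$ zeros on $H$ in $(1,\infty)$, counted with multiplicity. A nonzero $H$ of parity $\epsilon$ and degree at most $M$ has fewer. This proves the assertions on $\Lambda$.

For \eqref{odd}, use the same calculation with $j-1$ in place of $j$ and $\hat f=0$. The limit equations are the vanishing conditions on $H$ in \eqref{V}, and they are independent.
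\end{proof}

\subsection{General position}

\begin{LEM}\label{position}
Fix a subspace $W\subset P$ or $\Psi\subset P_0^*$, and let $\lambda,\lambda'$ be general.
\begin{enumerate}
\item Vanishing to given orders $n_k$ at the points $\lambda^k$, $k\geq1$, imposes $\min(\dim W,\sum n_k)$ conditions on $W$.
\item If $\Psi$ involves only the top $\beta+\nu$ coefficients, the pairing $\Psi\times V_\lambda\to\Co$ has maximal rank.
\item The pairing $\Lambda_{\lambda'}\times V_\lambda\to\Co$ has maximal rank.
\item If $\dim\Psi\le\beta/2$, the pairing $\Psi\times V_\lambda\to\Co$ has rank $\dim\Psi$.
\end{enumerate}
\end{LEM}

\begin{proof}
(1) We may assume that $\dim W=\sum n_k$. If the claim fails, some nonzero $f\in W\otimes\Co(\lambda)$ has the given zeros. Consider the upper convex hull of the points $(r,\deg_\lambda f_r)$. A zero at $\lambda^k$ gives a side of slope $-k$ whose polynomial has a nonzero root of multiplicity at least $n_k$, hence at least $n_k+1$ terms. So at least $1+\sum n_k$ of the points lie on the decreasing part of the hull. The corresponding $f_r$ have distinct degrees, so they are independent over $\Co$. This contradicts $\dim W=\sum n_k$.

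(2) We may assume that $\dim\Psi=\beta$. If the claim fails, there is a nonzero $v$ as in \eqref{V}, defined over $\Co(\lambda^{1/2})$, whose top $\beta+\nu$ coefficients span a $\Co$-vector space of dimension at most $\nu$.

Apply the argument of (1) to $H$. At least $c_{j-1}+1$ of the $c_{j-1}+\beta$ indices $\kappa,\dots,M'$ give points on the decreasing part of its hull. The last $\nu+1$ of them are among the top $\beta+\nu$ indices, and they lie where the slope is at most $-3/2$. As $\deg v_r=\deg H_r+r/2$, these $\nu+1$ coefficients of $v$ have distinct degrees, a contradiction.

(3) The annihilator of $\Lambda^+_{\lambda'}$ consists of the multiples in $P$ of a product of factors $(1-w\lambda'^{-k})(1-w^{-1}\lambda'^{-k})$. So, as $\lambda'\to\infty$, the space $\Lambda^+_{\lambda'}$ tends to the span of the top $\dim\Lambda^+_{\lambda'}$ coefficients. These are independent on $P_0$, and we apply (2) to the limit of $\Lambda_{\lambda'}$.

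(4) Put $p=\dim P_0$. By the Vandermonde determinant, the Taylor coefficients of $v(e^s)$ in degrees $j,j+2,\dots,j+2p-2$ are coordinates on $P_0$. Substitute $s=\delta t$ and let $\delta\to0$. Then $\Psi$ tends to a coordinate subspace. The space $V_\lambda$ tends to the $\beta$-dimensional space of the polynomials
$$\varphi(t)=B(t+\tfrac12)-B(t-\tfrac12),\qquad B(t)=b(t)\prod_{k\geq0}\big(t^2-(k+\tfrac12)^2\big)^{m_k},$$
where $b(-t)=(-1)^\kappa b(t)$ and $\deg b\le2\beta-2+\kappa$. We must show that any $d\le\beta/2$ coordinates are independent on this space, which is defined over $\mathbb R$. We have
\begin{gather*}
\varphi(t)=t^{j-1}\prod_{k\geq1}(t^2-k^2)^{m_k}\,\big(a(t)-a(-t)\big),\\
a(t)=b(t+\tfrac12)\prod_{k\geq1}(t+k)^{m_{k-1}-m_k}.
\end{gather*}

Let $b\ne0$ be real. The roots of $b(t+\frac12)$ are symmetric about $-\frac12$. So $a$ has at least $j-1$ more roots in the open left half plane than in the open right half plane. After removing the roots on the imaginary axis, the argument of $a(iy)$ therefore grows by at least $(j-1)\pi/2$ on $(0,\infty)$. Hence $a(iy)$ is real for at least $J-1$ positive values of $y$. It follows that $\varphi/t^j$, a polynomial in $t^2$ of degree at most $p-1$, has at least $\nu+J-1=p-\beta$ nonzero real roots, counted with multiplicity.

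Enlarge the $d$ given indices to a set $I$ of $\beta$ indices in which every run not containing an end has even length. To do so, add one index at the end of each odd run in turn, which takes at most $d$ steps, and then fill in from one end. If the coefficients of $\varphi$ in $I$ vanished, Descartes' rule would allow at most $p-1-\beta$ nonzero real roots. So the coordinates in $I$ are independent.
\end{proof}

\section{Maximal rank}

By Proposition \ref{limit} and semicontinuity, for very general $(E_a,p_a^\pm)$ the dimension of the space of relations in $\Sigma_D^\zeta$ is at most that of the space of solutions $f_e\in P$ of
\begin{equation}\label{system}
f_{a+1/2}-f_{a-1/2}\in V_{\lambda_a},\qquad\Lambda_{\lambda_a}(f_{a\pm1/2})=0,\qquad f_{e+n}=\zeta f_e,
\end{equation}
where $\lambda_1,\dots,\lambda_n$ are general. We call $f_{a+1/2}-f_{a-1/2}$ the \emph{jump} at $a$. For $D\le D_0$ we have $\beta\le\alpha\le\beta+1$, and Lemma \ref{position} gives the following, for a fixed subspace $W$ and general $\lambda,\lambda'$.
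\begin{itemize}
\item[(a)] $\Lambda_\lambda$ kills $V_\lambda$, and $V_\lambda\cap\ker\Lambda_{\lambda'}=0$.
\item[(b)] $\Lambda_\lambda$ has rank at least $\min(\dim W,j/10)$ on $W$, and rank $\alpha$ if $\dim W\geq j$.
\item[(c)] $V_\lambda\cap W=0$ if $W$ has codimension at least $j$.
\end{itemize}

\begin{LEM}\label{cyclic}
Let $j$ be large, and let $D=D_0-1$ or $D=D_0$.
\begin{enumerate}
\item If $n$ is even and $\zeta\ne1$, then \eqref{system} has no nonzero solution.
\item If $n\geq10j$, the solutions of \eqref{system} form a space of dimension at most $2j$. This space is zero if $\alpha=\beta+1$.
\end{enumerate}
\end{LEM}

\begin{proof}
We may specialize the $\lambda_a$, keeping every pair of neighbours general. By (a), a solution is determined by its value on one edge. Also by (a), the jump vanishes at any vertex whose two neighbours have the same parameter.

For (1), let two parameters alternate. All jumps vanish, so $f_e=\zeta f_e$.

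For (2), write $n=2r+m$ and take the sequence
$$\lambda_1,\lambda_1',\lambda_1,\lambda_2',\dots,\lambda_1,\lambda_r',\lambda_1,\ \lambda_2,\dots,\lambda_m .$$
We shall choose $m\le2j$, so that $r\geq4j$. The values on the edges adjacent to the first $2r+1$ vertices are congruent modulo $V_{\lambda_1}$. Therefore they lie in
$$W=\bigcap_{i=1}^r\big(V_{\lambda_1}+\ker\Lambda_{\lambda_i'}\big).$$
If $\alpha=\beta+1$, then by (b) each term lowers the dimension as long as it is at least $j$. In this case $W$ has codimension at least $4j$.

Suppose that $\zeta\ne1$. By (1) we may assume that $n$ is odd, and we take $m=3$. The sum of the jumps is $(\zeta-1)f_{1/2}$. So $f_{1/2}\in V_{\lambda_1}+V_{\lambda_2}+V_{\lambda_3}$, which gives the bound. If $\alpha=\beta+1$, the sum $W+V_{\lambda_2}+V_{\lambda_3}$ is direct by (c), so the last two jumps vanish. Then $f_{1/2}\in V_{\lambda_1}\cap\ker\Lambda_{\lambda_3}=0$.

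Suppose that $\zeta=1$. Let $m$ be the largest integer with $m\equiv n\pmod2$ and $m\beta\le\dim P-j$; thus $m=j+O(1)$. By (c) the sum of $V_{\lambda_1},\dots,V_{\lambda_m}$ is direct. The jumps add up to zero, so those at the last $m-1$ vertices vanish. Hence
$$f_{1/2}\in W\cap\ker\Lambda_{\lambda_2}\cap\dots\cap\ker\Lambda_{\lambda_m}.$$
Since $\dim P-m\beta<j+2\beta$, property (b) bounds the dimension of this space by $j+3\beta\le2j$. If $\alpha=\beta+1$, then $W$ has codimension at least $4j>13\beta$. The first $m-11$ kernels then bring the dimension below $j$, and the last ten bring it to zero.
\end{proof}

\begin{PROP}\label{ranks}
Let $j$ be large and $n\geq10j$. For every $\zeta$, the space $\Sigma^\zeta_{D_0-1}$ contains no nonzero relation, the relations in $\Sigma^\zeta_{D_0}$ have dimension at most $2j$, and $\Sigma^\zeta_{D_0+1}$ has rank at least $R$.
\end{PROP}

\begin{proof}
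The first two assertions follow from Lemma \ref{cyclic}. Let $D=D_0+1$, and consider \eqref{system} with all $f_e\in P_0$. At each vertex we take the equations $V_{\lambda_a}^\perp$ on the jump and the equations $\Lambda_{\lambda_a}$ on $f_{a+1/2}$.

A linear dependence among these equations is a sequence $\varphi_a\in V_{\lambda_a}^\perp\subset P_0^*$ with $\varphi_{a+1}-\varphi_a\in\Lambda_{\lambda_a}$ and $\varphi_{a+n}=\zeta^{-1}\varphi_a$. This is the system \eqref{system} in the space $P_0^*$, with the roles of $V$ and $\Lambda$ exchanged. Properties (a), (b) and (c) still hold:
\begin{itemize}
\item (a) follows from Lemma \ref{position}(3);
\item (b) follows from parts (4) and (2), since the top $\beta+\nu$ coefficients span a subspace of codimension $J-1$ in $P_0^*$;
\item (c) follows from part (1).
\end{itemize}
The proof of Lemma \ref{cyclic} used only these properties and the sizes of the spaces. So the equations are independent, and they have $n(\beta-\alpha)=n$ independent solutions in $P_0$.

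The jumps have no constant term, so passing from $P_0$ to $P$ adds at most $\kappa_\zeta$ solutions. We conclude by \eqref{dim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By section 3.1, it suffices to prove \eqref{goal2} for $|j-\sqrt N|\le5$, omitting $N=2D_0$ and $N=2D_0+2$ when $\ell$ is even. If $c$ is large, then $j$ is large, $n\geq10j$ and $n\geq100\ell$. Since $\RR_{g,\ell}$ is irreducible, we may use different lengths for different $j$ and $\zeta$.

With nearly constant lengths, $\overline{\mathcal S}$ is contained in $\Sigma_{D_0-1}$ if $N\le2D_0-1$, and contains $\Sigma_{D_0+1}$ if $N\geq2D_0+3$. In both cases we apply Proposition \ref{ranks}.

In the remaining cases $\ell$ is odd. Let $r_D$ be the rank of $\Sigma_D^\zeta$. The orbits of arcs of size $D$ give $n$ vectors in $\Sigma_D^\zeta$. We claim that any $t$ consecutive ones raise the rank of $\Sigma^\zeta_{D-1}$ by $\min(t,r_D-r_{D-1})$. Indeed, the $(E_a,p_a^\pm)$ are very general, so all ranks are invariant under rotation. Thus, if one vector depends on its $t$ predecessors modulo $\Sigma^\zeta_{D-1}$ and relations, then every vector does, and $r_D-r_{D-1}\le t$.

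Let $b$ be the dimension of the space of relations in $\Sigma_{D_0}^\zeta$. By Proposition \ref{ranks} and \eqref{dim},
$$b\le2j\le n/5,\qquad r_{D_0}-r_{D_0-1}=n-b,\qquad r_{D_0}+b\geq R,\qquad r_{D_0+1}\geq R.$$
So $n-b$ consecutive orbits of size $D_0$ are independent over $\Sigma^\zeta_{D_0-1}$, and together with it they span $\Sigma^\zeta_{D_0}$ modulo relations. Adding $b$ or more consecutive orbits of size $D_0+1$ gives rank at least $R$.

Choose the lengths by Lemma \ref{lengths}. If $N=2D_0$, then $\overline{\mathcal S}{}^\zeta$ contains no nonzero relation. If $N=2D_0+1$ or $N=2D_0+2$, it has rank at least $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Here $n$ is even and $\zeta\neq1$. Let $j$ be larger than an absolute constant $j_0$. By Lemma \ref{cyclic}(1) and \eqref{dim}, the space $\Sigma_{D_0}^\zeta$ has dimension $R$ and contains no nonzero relation. With nearly constant lengths, $\overline{\mathcal S}$ either contains $\Sigma_{D_0}$ or is contained in it. This proves \eqref{goal} for all $j>j_0$. If $G$ is large, the cases $j=j_0+1$ and $j=j_0+2$ give the surjectivity of the remaining maps.
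\end{proof}

\section{The class}

Let $k=2J-1$ be odd, let $g\geq c\ell$, and assume that $G=(k+1)(k+4)$. Then $\ell$ is odd. Take $j=k+2$. For every $\zeta$ we have $\dim\mathcal S^\zeta=R$.

On the moduli stack, taking jets along the diagonal gives a map of vector bundles of rank $R$. Its source has fibre $\mathcal S^\zeta$, and its target is filtered by the bundles with fibres $H^0(\omega_X^{2i+1})^\zeta$, for $1\le i\le J$. By Theorem \ref{main} its determinant is not identically zero. Let $\mathcal D^\zeta$ be the zero locus of this determinant. It is the locus where $\mu_k^\zeta$ is not injective.

Let $\lambda_1$ be the Hodge class of $C$. The torsion bundle $A$ does not affect rational Chern classes. So the source has first Chern class $(G-1)\lambda_1$, and by Mumford's formula \cite{mu} the bundle with fibre $H^0(\omega_X^m)^\zeta$ has first Chern class $(6m^2-6m+1)\lambda_1$. Since $G-1=4J^2+6J-1$, we obtain in $\operatorname{Pic}(\RR_{g,\ell})\otimes\mathbb Q$
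$$[\mathcal D^\zeta]=\Big(\sum_{i=1}^J(24i^2+12i+1)-(G-1)\Big)\lambda_1=(8J^3+14J^2+5J+1)\,\lambda_1 .$$

\end{document}
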